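\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\f}{\varphi}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Qbar}{{\bar{\QQ}}}
\newcommand{\hhat}{{\hat h}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Vcal}{\mathcal{V}}
\newcommand{\bfz}{\mathbf{z}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Fix}{\operatorname{Fix}}

\begin{document}

\title[Canonical Heights for Polynomial Maps]
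{Canonical Heights and Points of Maximal Height Growth for Polynomial Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 37P30; Secondary: 11G50, 14R10, 37P55}
\keywords{dynamical degree, arithmetic degree, canonical height, polynomial map}

\begin{abstract}
Let $\f$ be a dominant polynomial self-map of $\AA^N$, or of any affine
variety dominated by an affine space, defined over $\Qbar$ and having
dynamical degree $\delta_\f>1$. We prove that for almost every prime $p$
there is a $p$-adic open set on whose algebraic points
$h(\f^n(P))\asymp\deg(\f^n)$. At these points Silverman's canonical height
is finite and positive, and the arithmetic degree equals $\delta_\f$. Over
suitable number fields they make up a proportion of the points of $\AA^N$
arbitrarily close to one. The proof also shows, for all of these varieties,
that $\deg(\f^n)\asymp n^\ell\delta_\f^n$ with $\ell$ an integer smaller
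than the dimension. Nothing is assumed about algebraic stability or the
higher dynamical degrees.
\end{abstract}

\maketitle

\section{Introduction}

Let $\f:\AA^N\to\AA^N$ be a dominant polynomial map defined over $\Qbar$,
and let $h$ be the absolute logarithmic Weil height. The \emph{dynamical
degree} of $\f$ and the \emph{arithmetic degree} of $P\in\AA^N(\Qbar)$ are
\[
  \delta_\f=\lim_{n\to\infty}\deg(\f^n)^{1/n}
  \quad\text{and}\quad
  \alpha_\f(P)=\limsup_{n\to\infty}\max\bigl\{1,h(\f^n(P))\bigr\}^{1/n}.
\]
Silverman \cite{Si} proved that $\alpha_\f(P)\le\delta_\f$. To compare
heights and degrees more closely he introduced
\[
  \ell_\f=\inf\bigl\{\ell\ge0:\deg(\f^n)=O(n^\ell\delta_\f^n)\bigr\}
  \quad\text{and}\quad
  \hhat_\f(P)=\limsup_{n\to\infty}\frac{h(\f^n(P))}{n^{\ell_\f}\delta_\f^n},
\]
and he made the following conjecture, which we state for polynomial maps
only.

\begin{conjecture}[Silverman \cite{Si}]
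\label{conj}
\leavevmode
\begin{enumerate}
\item[(a)] The number $\ell_\f$ is an integer between $0$ and $N$.
\item[(b)] If $\delta_\f>1$ and the orbit of $P$ is Zariski dense, then
$\hhat_\f(P)>0$, and in particular $\alpha_\f(P)=\delta_\f$.
\end{enumerate}
\end{conjecture}

The last equality is the Kawaguchi--Silverman conjecture \cite{KS2}. A more
basic question comes first: does any algebraic orbit grow as fast as the
degrees do? For an arbitrary polynomial map, the best result that we know
of is that $\alpha_\f(P)$ can be made arbitrarily close to $\delta_\f$
\cite{MX}. This leaves open the possibility that $\alpha_\f(P)<\delta_\f$
for every $P$, and that the canonical height $\hhat_\f$ vanishes
identically.

We answer this question for all polynomial maps in all dimensions. The
method applies to a larger class of affine varieties $U\subset\AA^m$, for
which degrees and heights are defined in Section~\ref{sec:degrees}. We say
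that $U$ is \emph{dominated by an affine space} if there is a dominant
morphism $\AA^q\to U$. Examples include $\AA^N$ and the affine homogeneous
spaces of connected semisimple groups. An \emph{affine cone} is a
subvariety of $\AA^m$ defined by homogeneous equations. We write $|P|_p$
for the largest $p$-adic absolute value of a coordinate of $P$.

\begin{theorem}
\label{main}
Let $U$ be an irreducible affine variety of dimension $N\ge1$ over $\Qbar$
that is dominated by an affine space or is an affine cone. Let $\f:U\to U$
be a dominant morphism.
\begin{enumerate}
\item[(a)]
There is an integer $\ell$ with $0\le\ell<N$ such that
\[
  \deg(\f^n)\asymp n^\ell\delta_\f^n\quad\text{for $n\ge1$.}
\]
\item[(b)]
There is a linear recurrence sequence of positive integers
$a_n\asymp\deg(\f^n)$ with the following property. For all but finitely
many primes $p$ and every embedding $\Qbar\subset\Qbar_p$, there is a
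nonempty open set $W\subset U(\Qbar_p)$ and a function $c:W\to(0,\infty)$
such that
\[
  \log\bigl|\f^n(P)\bigr|_p=c(P)\,a_n
  \quad\text{for all $P\in W$ and all $n\ge0$.}
\]
\end{enumerate}
\end{theorem}

\begin{corollary}
\label{cor}
Suppose in addition that $\delta_\f>1$.
\begin{enumerate}
\item[(a)]
Every algebraic point $P\in W$ satisfies $h(\f^n(P))\asymp\deg(\f^n)$.
Hence
\begin{equation}
  \label{eq:goal}
  0<\hhat_\f(P)<\infty
  \quad\text{and}\quad
  \lim_{n\to\infty}h(\f^n(P))^{1/n}=\delta_\f.
\end{equation}
These points are Zariski dense in $U$.
\item[(b)]
Let $U=\AA^N$ and $\epsilon>0$. Every number field has a finite extension
$k$ such that the points of $\AA^N(k)$ satisfying \eqref{eq:goal} have
lower density at least $1-\epsilon$ when ordered by height.
\end{enumerate}
\end{corollary}

Thus Conjecture~\ref{conj}(a) holds for these maps, and the conclusion of
Conjecture~\ref{conj}(b) holds at most points in the sense of
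Corollary~\ref{cor}(b). We do not prove Conjecture~\ref{conj}(b) for every
Zariski dense orbit, and we do not treat general rational maps.
Section~\ref{sec:examples} indicates where the method stops.

The proof has three steps. We first replace the action of $\f$ on
valuations by a piecewise linear map $F$ on a finite fan, built from the
first $N$ iterates of $\f$. In general $F$ overestimates degrees, since it
ignores cancellation. However, a Krull dimension argument shows that no
cancellation is missed on a cone where $F$ acts linearly and invertibly
(Proposition~\ref{prop:exact}). We next use the Lefschetz fixed point
theorem to find such a cone on which the growth is maximal, including the
power of $n$ (Proposition~\ref{prop:fixed}). Finally, the initial forms of
the iterates of $\f$ on this cone satisfy a rational recurrence, and a
theorem of Hrushovski gives a point modulo $p$ at which none of them
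vanishes.

\section{Relation to earlier work}

\subsection{Points of large arithmetic degree}
Conjecture~\ref{conj} is known for monomial maps and for regular affine
automorphisms; see \cite{Si} and the references there. Jonsson and Wulcan
\cite{JW} constructed canonical heights for plane polynomial maps of small
topological degree, and Xie \cite{Xi} proved the Kawaguchi--Silverman
conjecture for large classes of surface maps. Points with
$\alpha_\f(P)=\delta_\f$ exist for surjective endomorphisms of smooth
projective varieties \cite{MSS}, and cohomologically hyperbolic maps are
studied in \cite{MW}. For an arbitrary dominant rational map and any
$\epsilon>0$, Matsuzawa and Xie \cite{MX} produce a dense set of points
with $\alpha_\f(P)>\delta_\f-\epsilon$.

The idea of forcing heights to grow by placing $P$ in a $p$-adic
neighborhood of infinity is due to Kawaguchi and Silverman \cite{KS1}, who
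applied it to certain maps, among them the algebraically stable polynomial
maps of the plane. Our use of Hrushovski's theorem to keep an orbit modulo
$p$ inside an open set follows Amerik \cite{Am}.

\subsection{Growth of degrees and heights}
Hu \cite{Hu} recently proved that every dominant rational map in dimension
$N$ satisfies $\deg(\f^n)=O(n^{2N-2}\delta_\f^n)$, and Hu and Song
\cite{HS} proved the same bound for heights when $\delta_\f>1$. These
results show that $\ell_\f$ is finite, but not that it is an integer. For
rational maps the bound $\ell_\f\le N$ can fail (see the discussion in
\cite{Hu}), and $\delta_\f$ can be transcendental \cite{BDJ}. Dang and
Favre \cite{DF} showed that $\ell_\f=0$ when $\delta_\f^2$ exceeds the
second dynamical degree.

\subsection{Valuations}
Favre and Jonsson \cite{FJ1,FJ2} determined the degree growth of polynomial
maps of $\AA^2$ by finding a fixed point in a tree of valuations, and that
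is the model for our approach. In higher dimension, eigenvaluations are
constructed in \cite{DF} and \cite{AX} when $\delta_\f^2$ exceeds the
second dynamical degree, and they imply that $\delta_\f$ is algebraic. An
eigenvaluation cannot detect a factor $n^\ell$, so we look instead for
orbits of valuations that are polynomial in $n$ after rescaling. These are
analogous to Kohlberg's invariant half-lines for piecewise linear maps
\cite{Ko}.

\section{Degrees and heights on affine varieties}
\label{sec:degrees}

Throughout the paper, $U\subset\AA^m$ and $\f$ are as in
Theorem~\ref{main}. We write $R$ for the coordinate ring of $U$, $K$ for
its function field, and $u_1,\dots,u_m\in R$ for the coordinates, which we
may assume are nonzero. The \emph{degree} of $g\in R$ is the smallest
degree of a polynomial in the $u_i$ that represents $g$. We set
\[
  d_n=\deg(\f^n)=\max_i\deg(u_i\circ\f^n)
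  \quad\text{and}\quad
  h(P)=h\bigl([1,u_1(P),\dots,u_m(P)]\bigr).
\]
Since $d_{n+n'}\le d_nd_{n'}$, the limit $\delta=\delta_\f=\lim d_n^{1/n}$
exists and
\begin{equation}
  \label{eq:fekete}
  d_n\ge\delta^n\ge1\quad\text{for all $n\ge0$.}
\end{equation}

\begin{proposition}
\label{prop:upper}
There is a constant $C$ such that for all $P\in U(\Qbar)$ and all $n\ge1$,
\[
  h(\f^n(P))\le d_nh(P)+C(d_0+\dots+d_{n-1}).
\]
\end{proposition}
\begin{proof}
We work over a number field. Fix a monic Gr\"obner basis of the ideal of
$U$ for a graded monomial order, and let $Q_{i,n}$ be the normal form of
$u_i\circ\f^n$. It has degree at most $d_n$. At a place $v$, let $|Q|_v$ be
the sum of the absolute values of the coefficients of $Q$ if $v$ is
archimedean, and their maximum otherwise. Below, $C_v\ge1$ denotes various
constants that equal $1$ for almost all $v$.

Choose positive integer weights on the variables for which the leading
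monomial of each basis element is strictly heavier than its other
monomials. By induction on the weight, passing to the normal form of a
polynomial of degree $D$ multiplies its norm by at most $C_v^D$. Now
$Q_{i,n+1}$ is the normal form of $Q_{i,n}(Q_{1,1},\dots,Q_{m,1})$, which
has degree at most $d_nd_1$. Hence $|Q_{i,n+1}|_v\le C_v^{d_n}|Q_{i,n}|_v$.
It remains to use
$|Q_{i,n}(P)|_v\le|Q_{i,n}|_v\max\{1,|P|_v\}^{d_n}$ and to sum over $v$.
\end{proof}

The hypothesis on $U$ enters only through the next lemma. For $U=\AA^N$ the
map in the lemma is $g(x)\mapsto g(x+t)$.

\begin{lemma}
\label{lem:spray}
There are a finite Galois extension $L/K$, a constant $C$, and a
$\Qbar$-algebra homomorphism $\sigma:R\to L[t_1,\dots,t_N]$ such that
\[
  \sigma(g)\big|_{t=0}=g
  \quad\text{and}\quad
  \deg g\le C\deg_t\sigma(g)
  \quad\text{for all nonzero $g\in R$.}
\]
\end{lemma}
\begin{proof}
If $U$ is a cone, take $L=K$ and $\sigma(u_i)=(1+t_1)u_i$.

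Otherwise let $\pi:\AA^q\to U$ be dominant. Restricting to a general affine
subspace, we may assume that $q=N$, so that $\pi^*$ embeds $R$ in
$\Qbar[y_1,\dots,y_N]$. Let $L$ be a Galois closure of $\Qbar(y)/K$ and put
$\sigma(g)=(\pi^*g)(y+t)$. Then $\deg_t\sigma(g)=\deg\pi^*g$, which is
positive for nonconstant $g$.

Let $\bar U\subset\PP^m$ be the closure of $U$, let $\tilde U$ be its
normalization, and let $H$ be the pullback to $\tilde U$ of the hyperplane
at infinity. The valuation attached to each component of $H$ extends to
$\Qbar(y)$, so $g$ has a pole of order $O(\deg\pi^*g)$ along it. Thus
$g\in R\cap H^0(\tilde U,nH)$ for some $n=O(\deg\pi^*g)$. The module
$\bigoplus_nH^0(\tilde U,nH)$ is finite over the homogeneous coordinate
ring of $\bar U$, and hence so is its submodule
$\bigoplus_nR\cap H^0(\tilde U,nH)$. Therefore $\deg g\le n+O(1)$.
\end{proof}

\section{Valuations and a piecewise linear map}

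Let $\Vcal$ be the set of valuations $v:K^*\to\RR$ that are trivial on
$\Qbar^*$, with the topology of pointwise convergence. We put
$v(0)=+\infty$, and we write $v\le v'$ if $v(g)\le v'(g)$ for all $g\in R$.
We define
\[
  (\f_*v)(g)=v(g\circ\f)
  \quad\text{and}\quad
  \|v\|=\max\{0,-v(u_1),\dots,-v(u_m)\}.
\]
Because $\f$ is a morphism of $U$, the map $\f_*$ preserves the order. It
is also clear that
\begin{equation}
  \label{eq:normbound}
  \|\f_*^nv\|\le d_n\|v\|.
\end{equation}

By resolution of singularities, we can choose a smooth projective variety
$X$ with a birational morphism to the closure $\bar U\subset\PP^m$, and a
simple normal crossings divisor $D=D_1+\dots+D_s$ on $X$, with the
following properties.
\begin{itemize}
\item
The pullback $H$ of the hyperplane at infinity is supported on $D$.
\item
The divisor of $u_i\circ\f^j$ is supported on $D$ for all $i$ and all
$0\le j<N$.
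\item
Each intersection $D_I=\bigcap_{a\in I}D_a$ is irreducible or empty.
\end{itemize}
Let $\Sigma\subset\RR^s$ be the union of the orthants $\RR_{\ge0}^I$ with
$D_I\ne\emptyset$. They have dimension at most $N$. For $v\in\Vcal$, let
$v(D_a)$ be the value of a local equation of $D_a$ at the center of $v$ on
$X$, and put
\[
  r(v)=\bigl(v(D_1),\dots,v(D_s)\bigr)\in\Sigma.
\]

Conversely, let $\kappa$ be the function field of $D_I$, and let $x_a$ for
$a\in I$ be local equations of the $D_a$. The completed local ring at the
generic point of $D_I$ is isomorphic to $\kappa[[x_a:a\in I]]$, so each
$g\in R$ has an expansion $g=\sum c_\beta x^\beta$ with $\beta\in\ZZ^I$
bounded below. A point $w\in\RR_{\ge0}^I$ defines the \emph{monomial
valuation}
\begin{equation}
  \label{eq:monomial}
  w(g)=\min\{\langle w,\beta\rangle:c_\beta\ne0\}.
\end{equation}
This embeds $\Sigma$ continuously in $\Vcal$, with $r(w)=w$. If $g$ is
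regular at the center of $v$, then $r(v)(g)\le v(g)$. For these standard
facts see \cite[\S\S3--4]{JM}.

\begin{definition}
We define $F:\Sigma\to\Sigma$ by $F(w)=r(\f_*w)$.
\end{definition}

\begin{lemma}
\label{lem:basic}
\leavevmode
\begin{enumerate}
\item[(a)]
We have $r(v)\le v$. If the divisor of $g$ is supported on $D$, then
$r(v)(g)=v(g)$, and this is an integral linear function of $r(v)$. Likewise
$\|v\|=\|r(v)\|$ is an integral linear function of $r(v)$.
\item[(b)]
We have $F^nw\le\f_*^nw$ for all $w\in\Sigma$ and all $n\ge0$.
\item[(c)]
The map $r$ is continuous, and $F$ is continuous, homogeneous, and
piecewise linear with integer coefficients.
\item[(d)]
There is a constant $C$ such that for every nonzero $g\in R$, the minimum
in \eqref{eq:monomial} is unchanged if we use only the exponents $\beta$
whose entries are at most $C\deg g$ in absolute value.
\end{enumerate}
\end{lemma}
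\begin{proof}
(a) Near the center of $v$, an element of $R$ is a regular function times a
Laurent monomial in the local equations of the $D_a$. The regular function
is a unit if the divisor is supported on $D$. Also $\|v\|=v(H)$.

(b) By induction, $F^{n+1}w\le\f_*F^nw\le\f_*^{n+1}w$.

(c) Write $D_a=A-A'$ with $A$ and $A'$ very ample. Then $v(A)$ is the
maximum of $-v(g)$ as $g$ runs over a basis of $H^0(X,A)\subset K$, and
similarly for $A'$. This shows that $r$ is continuous. The assertion about
$F$ follows from the same formula and \eqref{eq:monomial}.

(d) This is a form of Izumi's theorem (cf.\ \cite{BFJ}), for which we give
a direct proof. Let $y$ be a lift of a transcendence basis of $\kappa$.
Then $K$ is finite over $\Qbar(x,y)$, and on $\Qbar[x,y]$ the valuation $w$
is the minimum of the weights of the monomials in $x$. Multiplication by
each $u_i$ on $K$ is given by a fixed matrix over $\Qbar(x,y)$. Clearing
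denominators in the characteristic polynomial of $g$, we obtain an equation
$\sum_jb_jg^j=0$ with $b_j\in\Qbar[x,y]$ of degree $O(\deg g)$. Two of its
nonzero terms have the same value, so
\[
  w(g)=\frac{w(b_j)-w(b_{j'})}{j'-j}\quad\text{for some $j\ne j'$.}
\]
Thus $w(g)$ agrees at each point with one of finitely many linear forms
whose coefficients are $O(\deg g)$. An exponent $\beta$ that realizes the
minimum on an open set must be one of these forms, and such exponents
suffice to compute the minimum everywhere.
\end{proof}

We fix a subdivision of $\Sigma$ into a rational polyhedral fan such that
$F$ is linear on each cone. A \emph{cell} is the relative interior of a
nonzero cone of this fan. For each cell $\tau$ we fix a rational
$s$-by-$s$ matrix $M_\tau$ that agrees with $F$ on the closure of $\tau$.

\section{Linear cones}

\begin{definition}
A \emph{linear cone} is a nonempty convex cone $\Lambda$ that is contained
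in a single cell $\tau$ and is open in its linear span $E$, such that
$F(\Lambda)\subset\Lambda$ and $M_\tau$ is bijective on $E$.
\end{definition}

On a linear cone, the inequality of Lemma~\ref{lem:basic}(b) is an equality
for the coordinate functions.

\begin{proposition}
\label{prop:exact}
Let $\Lambda$ be a linear cone and let $w\in\Lambda$.
\begin{enumerate}
\item[(a)]
We have $w(u_i\circ\f^n)=(F^nw)(u_i)$ for all $i$ and all $n\ge0$. In
particular $\|\f_*^nw\|=\|F^nw\|$.
\item[(b)]
Let $z_{i,n}$ be the initial form of $u_i\circ\f^n$ with respect to $w$.
For $n\ge N$, the ideal of polynomial relations over $\Qbar$ satisfied by
the family $(z_{i,n+j})_{1\le i\le m,\,j\ge0}$ does not depend on $n$.
\end{enumerate}
\end{proposition}
\begin{proof}
Write $M=M_\tau$. The cell $\tau$ lies in the interior of an orthant
$\RR_{\ge0}^I$, and we expand functions along $D_I$. By
Lemma~\ref{lem:basic}(a), the function $w\mapsto(F^nw)(u_i)$ on $\Lambda$
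extends to a linear form $\lambda_{i,n}=\lambda_{i,0}\circ M^n$ on $E$. By
Lemma~\ref{lem:basic}(b), every exponent $\beta$ appearing in
$u_i\circ\f^n$ satisfies
\begin{equation}
  \label{eq:exponent}
  \langle w,\beta\rangle\ge\lambda_{i,n}(w)\quad\text{for all $w\in\Lambda$.}
\end{equation}
Since $\Lambda$ is open in $E$, equality at one point of $\Lambda$ implies
equality on all of $E$. For the moment, define
$z_{i,n}\in\kappa[x_a^{\pm1}:a\in I]$ to be the sum of the terms of
$u_i\circ\f^n$ for which equality holds. Part (a) says that $z_{i,n}\ne0$,
and once this is known, $z_{i,n}$ is the initial form.

Take variables $Z_{i,j}$ for $1\le i\le m$ and $j\ge0$, and let $\gp_n$ be
the kernel of the homomorphism
\[
  \Qbar[Z_{i,j}]\longrightarrow\kappa[x_a^{\pm1}:a\in I],
  \qquad Z_{i,j}\longmapsto z_{i,n+j}.
\]
We grade both rings by the dual of $E$, giving $Z_{i,j}$ degree
$\lambda_{i,j}$ and $x^\beta$ degree $\beta|_E$. The homomorphism sends
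degree $\gamma$ to degree $\gamma\circ M^n$. Since $M$ is bijective on $E$,
the prime ideal $\gp_n$ is homogeneous.

We claim that $\gp_n\subset\gp_{n+1}$. Let $Q$ be homogeneous of degree
$\gamma$, and let $g\in R$ be obtained from $Q$ by substituting
$u_i\circ\f^j$ for $Z_{i,j}$. Fix any $w\in\Lambda$. By
\eqref{eq:exponent}, all terms of $g\circ\f^n$ have weight at least
$\gamma(M^nw)$, and those of exactly this weight add up to $Q(z_{i,n+j})$.
Hence
\[
  Q\in\gp_n\quad\Longleftrightarrow\quad w(g\circ\f^n)>\gamma(M^nw).
\]
If $Q\in\gp_n$, we apply this criterion at the point $Fw=Mw\in\Lambda$ and
obtain
\[
  w(g\circ\f^{n+1})=(\f_*w)(g\circ\f^n)\ge(Fw)(g\circ\f^n)>\gamma(M^{n+1}w).
\]
Thus $Q\in\gp_{n+1}$, which proves the claim.

The quotient by $\gp_0$ is a domain of transcendence degree at most $N$
over $\Qbar$, and each strict inclusion in the chain
$\gp_0\subset\gp_1\subset\cdots$ lowers the transcendence degree. So
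$\gp_n=\gp_{n+1}$ for some $n\le N$. Moreover $\gp_{n+1}$ is always the
preimage of $\gp_n$ under the shift $Z_{i,j}\mapsto Z_{i,j+1}$, so one
equality implies all later ones. Therefore
\[
  \gp_0\subset\gp_1\subset\dots\subset\gp_N=\gp_{N+1}=\cdots.
\]

It remains to check that $Z_{i,0}\notin\gp_N$. For $0\le j<N$ the divisor
of $u_i\circ\f^j$ is supported on $D$, so Lemma~\ref{lem:basic}(a) gives
\[
  (F^{N-j}w)(u_i\circ\f^j)=(F^{N-j-1}w)(u_i\circ\f^{j+1}).
\]
Hence $(F^Nw)(u_i)=w(u_i\circ\f^N)$, which means that $z_{i,N}\ne0$. So
$Z_{i,0}$ lies in none of the ideals $\gp_n$, and every $z_{i,n}$ is
nonzero. This proves both parts.
\end{proof}

\begin{definition}
A point $w\in\Sigma$ is a \emph{polynomial point} if the points $F^nw$ for
$n\ge0$ all lie in one cell and $\delta^{-n}F^nw$ is a polynomial function
of $n$. The \emph{order} of $w$ is the degree of this polynomial.
\end{definition}

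If $w$ is a polynomial point in the cell $\tau$, then $M_\tau-\delta$ is
nilpotent on the span of its orbit. This span has dimension at most $N$, so
the order of $w$ is less than $N$.

\begin{corollary}
\label{cor:eigen}
\leavevmode
\begin{enumerate}
\item[(a)]
If $w$ is a polynomial point, then $\|\f_*^nw\|=\|F^nw\|$ for all $n\ge0$.
\item[(b)]
If $w\in\Sigma$ is nonzero and $Fw=\alpha w$, then $\alpha\le\delta$.
\end{enumerate}
\end{corollary}
\begin{proof}
(a) The relative interior of the convex cone generated by the orbit of $w$
is a linear cone whose closure contains $w$. Apply
Proposition~\ref{prop:exact}(a) and continuity.

(b) We may assume that $\alpha>0$, so the ray through $w$ is a linear cone.
Then $\alpha^n\|w\|=\|\f_*^nw\|\le d_n\|w\|$, which suffices if $\|w\|>0$.
If $\|w\|=0$, then $w$ is nonnegative on $R$, so $w(g)>0$ for some nonzero
$g\in R$. Lemma~\ref{lem:basic}(b,d) gives
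$\alpha^nw(g)\le w(g\circ\f^n)=O(d_n)$.
\end{proof}

\section{A fixed point theorem}

For $w\in\Sigma$, let $|w|$ be the sum of the coordinates of $w$, and let
$\Sigma_1$ be the compact polyhedron defined by $|w|=1$. We call a nonempty
space \emph{acyclic} if it has the rational cohomology of a point.

We use the following form of the Lefschetz theorem, for what are known as
compact absorbing contractions; see \cite{Go,GD}.

\begin{theorem}
\label{thm:lefschetz}
Let $\Omega$ be an acyclic open subset of a compact polyhedron, and let
$\psi:\Omega\to\Omega$ be continuous. Suppose that there is an open set
$V\subset\Omega$ that meets every forward orbit, such that $\psi(V)$ is
contained in a compact subset of $V$. Then $\psi$ has a fixed point.
\end{theorem}

\begin{proposition}
\label{prop:fixed}
Let $G:\Sigma\to[0,\infty)$ be continuous, homogeneous of degree one, and
convex on each orthant. Suppose that $G\circ F\ge\delta G$ and that the set
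\[
  \Omega=\{w\in\Sigma_1:G(w)>0\}
\]
is acyclic. Then there is a polynomial point $w$ with $G(w)>0$.
\end{proposition}
\begin{proof}
Suppose that $G$ vanishes at every polynomial point. Orbits in $\Omega$ may
drift toward the zero set of $G$, so we will compose $F$ with maps that
push away from this set.

Let $B$ be the maximum of $|Fw|$ on $\Sigma_1$, and fix $C>0$ with
$\delta(1+C)\ge2B$. Every $e\in\Sigma_1$ has a neighborhood $N_e$ in
$\Sigma_1$ such that for all $y\in N_e$, the closure of the cell of $y$
contains $e$, and $y+t(y-e)$ lies in the cell of $y$ for $0\le t\le N+C$.
By a \emph{push} we mean a map
\[
  \rho(y)=y+\sum_i\chi_i(y)(y-e_i)
\]
on $\Sigma_1$, given by finitely many \emph{centers} $e_i\in\Sigma_1$ with
$G(e_i)=0$ and continuous functions $\chi_i\ge0$ supported in $N_{e_i}$,
whose sum $\chi$ is at most $N+C$. Since cells are convex, $\rho(y)$ is a
point of $\Sigma_1$ in the same cell as $y$. We have
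\begin{equation}
  \label{eq:push}
  \bigl(1+\chi(y)\bigr)y=\rho(y)+\sum_i\chi_i(y)e_i,
\end{equation}
so the convexity of $G$ gives
\begin{equation}
  \label{eq:gain}
  G(\rho(y))\ge\bigl(1+\chi(y)\bigr)G(y).
\end{equation}
To a push we attach the compact set
\[
  \Fix(\rho)=\bigl\{y\in\Sigma_1:
    \text{$F(\rho(y))=cy$ for some $c\ge\delta(1+\chi(y))$}\bigr\}.
\]

\emph{Step 1. If the centers of $\rho$ are polynomial points, then every
$y\in\Fix(\rho)$ is a polynomial point. Its order is greater than the order
of each center $e_i$ with $\chi_i(y)>0$.}

Put $w=\rho(y)$, $e=\sum\chi_i(y)e_i$ and
$\alpha=c/(1+\chi(y))\ge\delta$. By \eqref{eq:push} we have
$Fw=\alpha(w+e)$. Let $\tau$ be the cell of $w$. The centers that occur in
$e$ have their whole orbits in the closure of $\tau$, where $F$ is linear.
By induction on $n$ we find that
\[
  \alpha^{-n}F^nw=w+\sum_{j<n}\alpha^{-j}F^je\in\tau.
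\]
If $\alpha>\delta$, this sequence converges to a nonzero eigenvector of $F$
with eigenvalue $\alpha$, contradicting Corollary~\ref{cor:eigen}(b). So
$\alpha=\delta$, and $w$ and $y=c^{-1}Fw$ are polynomial points. Summation
raises the degree of a nonzero polynomial by one, and the contributions of
different centers cannot cancel because all coordinates are nonnegative.
This proves Step~1.

\emph{Step 2. There is a push $\rho_N$ with $\chi\le N$ and
$\Fix(\rho_N)=\emptyset$.}

Let $\rho_0$ be the identity, with no centers. Suppose that $\rho_j$ has
been constructed and that its centers are polynomial points. By Step~1 the
set $\Fix(\rho_j)$ consists of polynomial points, so $G$ vanishes on it. We
form $\rho_{j+1}$ by adding finitely many centers taken from
$\Fix(\rho_j)$, with new functions $\chi_i$ whose sum is at most $1$ and is
positive on $\Fix(\rho_j)$.

If $y\in\Fix(\rho_{j+1})$, then one of the new functions is positive at
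$y$. For otherwise $y$ would belong to $\Fix(\rho_j)$, where their sum is
positive. It follows by induction from Step~1 that every point of
$\Fix(\rho_j)$ has order at least $j$. No polynomial point has order $N$ or
more, so $\Fix(\rho_N)$ is empty.

\emph{Step 3. The set $\Fix(\rho_N)$ is not empty.}

Let $\epsilon>0$. We add to $\rho_N$ finitely many centers in the zero set
of $G$, with functions supported within distance $\epsilon$ of their
centers, whose sum is at most $C$ and equals $C$ near the zero set. Call
the resulting push $\rho$. It differs from $\rho_N$ by at most $C\epsilon$,
and there is an $\eta>0$ such that $\chi(y)\ge C$ whenever $G(y)<\eta$.

By \eqref{eq:gain}, the formula $\psi(y)=F(\rho(y))/|F(\rho(y))|$ defines a
continuous self-map of $\Omega$, and
\[
  G(\psi(y))\ge\frac{\delta(1+\chi(y))}{B}\,G(y)
  \ge\min\Bigl\{2G(y),\frac{\delta\eta}{B}\Bigr\}.
\]
So Theorem~\ref{thm:lefschetz} applies with $V=\{G>\delta\eta/2B\}$, and
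there is a point $y\in\Omega$ with $F(\rho(y))=cy$ for some $c>0$. Applying
$G$ and using \eqref{eq:gain} shows that $c\ge\delta(1+\chi(y))$. The
function $\chi$ of $\rho$ is at least that of $\rho_N$. Hence any limit
point of these $y$ as $\epsilon\to0$ belongs to $\Fix(\rho_N)$.

Steps 2 and 3 contradict one another, which completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{main}(a)}

We first construct functions to which Proposition~\ref{prop:fixed} applies.
Let $n_k\to\infty$ be integers, and let $0<y_k<1$ be real numbers with
$y_k\to1$ and $y_k^{n_k}\to0$. For $v\in\Vcal$ put
\[
  G_k(v)=\frac1{S_k}\sum_{j=0}^{n_k}(y_k\delta)^j\|\f_*^{n_k-j}v\|,
  \qquad
  S_k=\sum_{j=0}^{n_k}(y_k\delta)^jd_{n_k-j}.
\]
By \eqref{eq:normbound} we have $0\le G_k(v)\le\|v\|$. We let $G(v)$ be the
limit of $G_k(v)$ along a fixed nonprincipal ultrafilter.

\begin{lemma}
\label{lem:green}
The restriction of $G$ to $\Sigma$ satisfies the hypotheses of
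Proposition~\ref{prop:fixed}.
\end{lemma}
\begin{proof}
The function $v\mapsto\|\f_*^nv\|$ is homogeneous and reverses the order on
$\Vcal$. On each orthant it is convex by \eqref{eq:monomial}, and it has
Lipschitz constant $O(d_n)$ by Lemma~\ref{lem:basic}(d). Hence $G$ is
homogeneous and reverses the order, and it is convex and continuous on each
orthant. Shifting the index of summation and using $S_k\ge\delta^{n_k}$,
which follows from \eqref{eq:fekete}, we get
\[
  G_k(\f_*v)\ge y_k\delta\bigl(G_k(v)-y_k^{n_k}\|v\|\bigr).
\]
Therefore $G(Fw)\ge G(\f_*w)\ge\delta G(w)$.

It remains to prove that $\Omega$ is acyclic. Let $L$ and $\sigma$ be as in
Lemma~\ref{lem:spray}, and write $\sigma(g)=\sum_\gamma\sigma_\gamma(g)t^\gamma$.
The valuation $v_0(g)=-\deg_t\sigma(g)$ satisfies $\|\f_*^nv_0\|\ge d_n/C$.
So $G(r(v_0))\ge G(v_0)>0$, and in particular $\Omega$ is nonempty.

Let $\Omega_L$ be the space of real valuations of $L$ whose restriction to
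$K$ lies in $\Omega$. For $v\in\Omega_L$, $0\le a\le1$ and
$-1\le b\le+\infty$, the formula
\[
  v_{a,b}(g)=\min_{\sigma_\gamma(g)\ne0}
     \bigl(a\,v(\sigma_\gamma(g))+b\deg t^\gamma\bigr)
\]
for nonzero $g\in R$ defines an element of $\Vcal$, namely the pullback by
$\sigma$ of a Gauss valuation. (When $b=+\infty$, only $\gamma=0$
contributes.) It depends continuously on $(v,a,b)$. The term $\gamma=0$
shows that $v_{a,b}\le av|_K$, so $G(v_{a,b})>0$ when $a>0$. Also
$v_{1,\infty}=v|_K$ and $v_{0,-1}=v_0$.

Now move $(a,b)$ from $(1,\infty)$ to $(1,-1)$ and then to $(0,-1)$. Along
this path $G(r(v_{a,b}))\ge G(v_{a,b})>0$, so the points
$r(v_{a,b})/|r(v_{a,b})|$ lie in $\Omega$. They give a homotopy from the
restriction map $\Omega_L\to\Omega$ to a constant map. When $L=K$, as for
$U=\AA^N$, this says that $\Omega$ is contractible.

In general, the valuations of $L$ lying over $\Sigma_1$ form a compact
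Hausdorff space, because the values of an element of $L^*$ are bounded in
terms of the coefficients of its minimal polynomial. The Galois group acts
transitively on the fibers, so $\Omega$ is the quotient of $\Omega_L$ by a
finite group. Its sheaf cohomology with rational coefficients therefore
injects into that of $\Omega_L$ \cite[\S II.19]{Br}. Since the quotient map
is null-homotopic, $\Omega$ is acyclic.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{main}$\textup{(a)}]
By Lemma~\ref{lem:green} and Proposition~\ref{prop:fixed}, applied to any
choice of $n_k$ and $y_k$, there is a polynomial point $w$ with
$\|w\|\ge G(w)>0$. For every polynomial point with $\|w\|>0$, the function
$\delta^{-n}\|F^nw\|$ is a polynomial in $n$ of degree less than $N$, and
it is positive for all $n\ge0$ because the orbit stays in one cell. Let
$\ell$ be the largest degree that occurs. Corollary~\ref{cor:eigen}(a) and
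\eqref{eq:normbound} give $d_n\gg n^\ell\delta^n$.

Suppose that $A_k=d_{n_k}/(n_k^\ell\delta^{n_k})$ tends to infinity for
some sequence $n_k\to\infty$. Discarding finitely many terms, we form $G$
using
\[
  y_k=1-\max\{A_k^{-1/2},n_k^{-1/2}\}.
\]
Every polynomial point $w$ satisfies
$\|\f_*^nw\|=O((n+1)^\ell\delta^n)$. Since $S_k\ge d_{n_k}$, it follows
that
\[
  G_k(w)\ll\frac{n_k^\ell\delta^{n_k}}{(1-y_k)d_{n_k}}\le A_k^{-1/2}.
\]
Thus $G$ vanishes at every polynomial point, contradicting
Proposition~\ref{prop:fixed}. Hence $d_n\ll n^\ell\delta^n$.
\end{proof}

\section{Proof of Theorem~\ref{main}(b) and Corollary~\ref{cor}}

Polynomial points need not be rational, so we first perturb one of them.

\begin{lemma}
\label{lem:rational}
There is a linear cone containing a primitive integer vector $w$ such that
$\|F^nw\|\asymp(n+1)^\ell\delta^n$ for $n\ge0$.
\end{lemma}
\begin{proof}
Let $v$ be a polynomial point with $\|F^nv\|\asymp(n+1)^\ell\delta^n$, let
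$\tau$ be its cell, and put $M=M_\tau$. As an eigenvalue of $M$, the number
$\delta$ is algebraic. Let $q$ be its minimal polynomial over $\QQ$, and
let $E\subset\RR^s$ be the smallest subspace defined over $\QQ$ that
contains the orbit of $v$. By minimality, $E$ lies in the span of $\tau$,
is stable under $M$, and is killed by $q(M)^N$. In particular $M$ is
bijective on $E$. Note that a rational linear form that vanishes on the
orbit of $v$ vanishes on $E$.

We claim that all roots of $q$ have absolute value at most $\delta$. Choose
$i$ with $v(u_i)\ne0$, and let $\lambda$ be the integral linear form
$w\mapsto w(u_i)$. Let $v'$ be in the relative interior of the cone
generated by the orbit of $v$. By Proposition~\ref{prop:exact}(a) and
Lemma~\ref{lem:basic}(d), the function $u_i\circ\f^n$ has an exponent
$\beta$ of size $O(d_n)$ for which equality holds in \eqref{eq:exponent} at
$v'$. Then $\beta$ and $\lambda\circ M^n$ agree on the orbit of $v$, and
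hence on $E$. So $\lambda\circ M^n|_E$ has size $O(d_n)$. But $\lambda|_E$
is a nonzero rational vector killed by a power of $q$ applied to the
transpose of $M$, so it has a nonzero component in the generalized
eigenspace of every root of $q$. The claim follows.

The cell $\tau$ is cut out of its span by finitely many inequalities
$\mu>0$ with $\mu$ a rational linear form. Let $\mu$ be one of these forms,
or the form $\|\cdot\|$. Then $\delta^{-n}\mu(M^nv)$ is a polynomial, say
of degree $b$, that is positive for all $n\ge0$. So
$\mu(M^nv)\asymp(n+1)^b\delta^n$. The rational forms
$\mu\circ M^nq(M)^{b+1}$ vanish on the orbit of $v$, and hence on $E$.
Since the roots of $q$ are simple and at most $\delta$ in absolute value,
we conclude that
\[
  \mu(M^ne)=O\bigl((n+1)^b\delta^n\bigr)
  \quad\text{uniformly for $e$ in the unit ball of $E$.}
\]
Therefore every $w\in E$ close enough to $v$ has $M^nw\in\tau$ for all
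$n\ge0$ and $\|M^nw\|\asymp(n+1)^\ell\delta^n$. The interior in $E$ of the
set
\[
  \{w\in E:M^nw\in\tau\text{ for all }n\ge0\}
\]
is thus a linear cone containing $v$. Take a rational point of it near $v$
and rescale.
\end{proof}

We also need the following theorem of Hrushovski \cite{Hr}, for which
Varshavsky \cite{Va} gave a geometric proof.

\begin{theorem}
\label{thm:hrushovski}
Let $Z$ be a geometrically irreducible variety over a finite field, with
Frobenius endomorphism $\operatorname{Fr}$. Let $\Gamma\subset Z\times Z$
be a geometrically irreducible locally closed subvariety that dominates
both factors. Then for all large $b$ there is a geometric point $\xi$ of
$Z$ with $(\xi,\operatorname{Fr}^b\xi)\in\Gamma$.
\end{theorem}

Suppose that $\Gamma$ is the graph of a dominant rational self-map of $Z$
defined over the finite field, taken over its domain of definition. The map
commutes with $\operatorname{Fr}$, so the whole orbit of $\xi$ is defined
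and stays in $Z$.

\begin{proof}[Proof of Theorem~$\ref{main}$\textup{(b)}]
Let $w$ be as in Lemma~\ref{lem:rational}, and put
$a_n=\|F^nw\|=\|\f_*^nw\|$. This is a linear recurrence sequence of
positive integers, and $a_n\asymp d_n$.

The valuation $w$ is divisorial with value group $\ZZ$. So there are a
smooth affine variety $\Spec B$ with function field $K$ and a prime element
$t\in B$ such that $w$ is the order of vanishing along $t=0$. After
shrinking $\Spec B$, we may assume that $\Spec B[1/t]$ is an open subset of
$U$. Write
\begin{equation}
  \label{eq:factor}
  u_i\circ\f^n=t^{e_{i,n}}b_{i,n}
  \quad\text{with $b_{i,n}\in B$ and $b_{i,n}\notin tB$.}
\end{equation}
Let $T$ be the initial form of $t$. The initial form
$z_{i,n}=T^{e_{i,n}}(b_{i,n}\bmod t)$ is a nonzero regular function on the
irreducible variety
\[
  Y=\Spec\,(B/tB)[T^{\pm1}].
\]

The $z_{i,n}$ with $n\ge N$ generate a subfield of $\Qbar(Y)$. This
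subfield is finitely generated, say by those with $N\le n\le N+J$. Put
\[
  \bfz_n=(z_{i,n+j})_{1\le i\le m,\;0\le j\le J}.
\]
There are polynomials $H_0,\dots,H_m$ with $H_0(\bfz_N)\ne0$ such that
\begin{equation}
  \label{eq:recurrence}
  H_0(\bfz_n)\,z_{i,n+J+1}=H_i(\bfz_n)
\end{equation}
for $n=N$. By Proposition~\ref{prop:exact}(b), this identity holds for all
$n\ge N$, and the maps $\bfz_n:Y\to\AA^{m(J+1)}$ for $n\ge N$ have images
with the same closure $Z$. Hence \eqref{eq:recurrence} defines a dominant
rational map $g:Z\dashrightarrow Z$, regular where $H_0\ne0$, with
$\bfz_{n+1}=g\circ\bfz_n$. Let $Y^0\subset Y$ be the open set where
$z_{i,n}\ne0$ for all $i$ and all $n\le N+J$. Choose a nonempty open set
$Z^0\subset Z$ that is contained in $\bfz_N(Y^0)$ and on which $H_0\ne0$.
All coordinates are nonzero on $Z^0$.

We spread out these finitely many data over the ring $\Ocal$ of
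$S$-integers of a number field. For $S$ large enough, we have a smooth
$\Ocal$-algebra $\Bcal$ that is a model of $B$, and the following hold.
\begin{itemize}
\item
The ring $\Ocal[u_1,\dots,u_m]$ is stable under $\f^*$ and lies in
$\Bcal[1/t]$, and $\Bcal/t\Bcal$ is flat over $\Ocal$.
\item
Modulo each nonzero prime of $\Ocal$, the variety $Z^0$ is nonempty and
geometrically irreducible, the map $g$ is dominant, and $Z^0$ is contained
in $\bfz_N(Y^0)$.
\end{itemize}
The first condition implies that $b_{i,n}\in\Bcal$ for \emph{every} $n$,
and that the identities \eqref{eq:recurrence} hold over $\Ocal$ for every
$n\ge N$.

Let $p$ be a prime that lies below no place of $S$, and fix an embedding
$\Qbar\subset\Qbar_p$. By Theorem~\ref{thm:hrushovski} there is a point
$\xi\in Z^0(\bar\FF_p)$ whose orbit under $g$ stays in $Z^0$. Choose
$\zeta\in Y^0(\bar\FF_p)$ with $\bfz_N(\zeta)=\xi$. By
\eqref{eq:recurrence} and induction, $\bfz_n(\zeta)=g^{n-N}(\xi)\in Z^0$
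for all $n\ge N$. So none of the $z_{i,n}$ vanishes at $\zeta$.
Equivalently, none of the $b_{i,n}$ vanishes at the image $\zeta_0$ of
$\zeta$ in $\Spec\Bcal/t\Bcal$.

Let $W$ be the set of points $P$ of $\Spec\Bcal$ with values in the
valuation ring of $\Qbar_p$ that reduce to $\zeta_0$ and satisfy
$t(P)\ne0$. This is an open subset of $U(\Qbar_p)$, and it is nonempty by
Hensel's lemma. For $P\in W$ we have $|b_{i,n}(P)|_p=1$ and
$0<|t(P)|_p<1$. Hence \eqref{eq:factor} gives
\[
  \log|\f^n(P)|_p=\max_i(-e_{i,n})\cdot\log|t(P)|_p^{-1}
  =a_n\log|t(P)|_p^{-1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~$\ref{cor}$]
(a) Let $k$ be a number field over which $U$, $\f$ and $P$ are defined. All
local contributions to the height are nonnegative, so
\[
  h(\f^n(P))\ge\frac{c(P)a_n}{[k:\QQ]}\gg n^\ell\delta^n.
\]
Since $\delta>1$, Proposition~\ref{prop:upper} and Theorem~\ref{main}(a)
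give $h(\f^n(P))\ll n^\ell\delta^n$. The algebraic points are dense in the
nonempty open set $W$, so they are Zariski dense in $U$.

(b) Fix $p$ and $W$. Enlarge the given number field to a field $k_0$ that
contains the coefficients of $\f$ and the coordinates of a point of $W$.
Let $\gp$ be the place of $k_0$ given by the embedding, and let $k_\gp$ be
the completion. Then $W$ contains a nonempty compact open subset $W_0$ of
$\AA^N(k_\gp)$. Let $\mu>0$ be its measure for the standard invariant
probability measure on $\PP^N(k_\gp)$.

Choose $b$ with $(1-\mu)^b<\epsilon$, and choose an extension $k/k_0$ of
degree $b$ in which $\gp$ splits completely. The points of $\PP^N(k)$,
ordered by height, are equidistributed in the product of the $b$ copies of
$\PP^N(k_\gp)$ indexed by the places above $\gp$. This is Schanuel's
theorem with congruence conditions; see \cite{Pe}. So a proportion
$1-(1-\mu)^b$ of the points lie in $W_0$ at one or more of these places,
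and the argument in (a) applies to each such point.
\end{proof}

\section{Examples and remaining questions}
\label{sec:examples}

\begin{example}
The condition modulo $p$ in the definition of $W$ cannot be dropped.
Consider
\[
  \f(x,y,z)=\bigl(x^2(y-z)+1,\;y^2,\;z^2+yz\bigr).
\]
The monomial valuation with $w(x)=-a$ and $w(y)=w(z)=-b$, where $a,b>0$,
is sent to the one with parameters $(2a+b,2b)$. Hence
$\deg(\f^n)=2^n+n2^{n-1}$. Take a point with $|x|_p>1$ and
$|y|_p=|z|_p>1$. The ratio $z/y$ evolves by $s\mapsto s^2+s$, and the first
coordinate follows the predicted recurrence as long as this ratio is not
congruent to $1$. If the ratio ever equals $1$, the first coordinate is
reset to $1$.
\end{example}

\begin{example}
The proof needs some hypothesis on $U$. On the torus $\mathbb{G}_m^2$, the
map $(x,y)\mapsto(xy^2,x^{-2}y)$ of Hasselblatt and Propp \cite{HP} rotates
the plane of monomial valuations by an irrational angle, and it has no
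polynomial points. Here $\Omega$ is a circle, so the Lefschetz argument
gives nothing. Conjecture~\ref{conj} is known for this map by other methods
\cite{Si}. We do not know whether Theorem~\ref{main}(a) and
Corollary~\ref{cor}(a) hold for all affine varieties.
\end{example}

\begin{example}
The map $\f(x,y)=(y,y^2-x^3)$ has $\deg(\f^n)=3\cdot2^{n-1}$, and every
algebraic point with $|y|_p=|x|_p^2>1$ at some finite place has arithmetic
degree $2$. Our results say nothing about a hypothetical integral orbit on
which $y^2$ and $x^3$ nearly cancel at every step, so that the heights grow
like $(3/2)^n$. Ruling out such an orbit is a Diophantine problem that any
proof of Conjecture~\ref{conj}(b) for all Zariski dense orbits must solve.
\end{example}

\end{document}
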